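\documentclass[11pt]{article}

\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\cd}{cd}
\newcommand{\Fe}{\mathrm{F}_4^{-20}}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\F}{\mathbb{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

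\begin{document}

\title{\textbf{A sharp dimension gap for discrete subgroups of $\mathrm{Sp}(n,1)$, $n\geq 7$, and new vanishing for $\mathrm{F}_4^{-20}$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a discrete, torsion-free subgroup of $\Sp(n,1)$ or $\Fe$ with infinite covolume and no parabolic elements. We prove that $\Gamma$ has a classifying space of dimension at most $4n-4$ when $\Gamma<\Sp(n,1)$ and $n\geq 7$. This is optimal. We obtain the bound $4n-3$ for $3\leq n\leq 6$ and the bound $11$ for $\Fe$. Connell--Farb--McReynolds had proved the bounds $4n-2$ and $12$ for the homological dimension. The new ingredient is a lower bound on the mean curvature of stable hypersurfaces in quaternionic and Cayley hyperbolic manifolds. It also widens Corlette's gap for the critical exponent in $\Fe$ and in $\Sp(n,1)$, $n\geq 4$.
\end{abstract}

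\section{Introduction}

The rigidity of lattices in $\Sp(n,1)$, $n\geq 2$, and $\Fe$ has a counterpart in infinite covolume. Corlette \cite{Cor90} showed that the critical exponent of a discrete subgroup that is not a lattice stays a definite distance below that of a lattice. Carron--Pedon \cite{CP} found a topological version of this gap, for homology in codimension one with trivial coefficients. Connell--Farb--McReynolds \cite{CFM}, extending a method of Kapovich \cite{Kap}, treated all coefficients. They proved that a finitely generated, torsion-free, discrete subgroup $\Gamma$ with infinite covolume and no parabolic elements has homological dimension $\hd(\Gamma)\leq 4n-2$ in $\Sp(n,1)$, and $\hd(\Gamma)\leq 12$ in $\Fe$.

The obvious examples have smaller dimension. A cocompact lattice in $\Sp(n-1,1)<\Sp(n,1)$ has dimension $4n-4$, and one in $\Spin(8,1)<\Fe$ has dimension $8$. It is natural to ask whether these examples are extremal.

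We show that they are in $\Sp(n,1)$ for every $n\geq 7$, and we lower the known bound in all other cases except $\Sp(2,1)$. The argument of \cite{CFM} passes through the critical exponent. Ours compares two mean curvatures instead: that of a tube around a minimal variety of small codimension, and the least one that a stable hypersurface can have.

\subsection{Results}

Let $X=\Hy^n_\F$ be quaternionic hyperbolic $n$--space ($n\geq 2$, $d=4$) or the Cayley hyperbolic plane ($n=2$, $d=8$). Here $d=\dim_{\mathbb R}\F$, and sectional curvatures lie in $[-4,-1]$. Throughout, $\Gamma$ is a discrete, torsion-free subgroup of $\Sp(n,1)$ or $\Fe$, respectively, and $M=X/\Gamma$. We do not assume that $\Gamma$ is finitely generated.

\begin{thm}[{\bf Dimension theorem}]\label{thm:main}
Suppose that $\Vol(M)=\infty$ and that $\Gamma$ has no parabolic elements. Set
\[
m=\begin{cases}
4n-4 & \text{for } \Sp(n,1),\ n\geq 7,\\
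4n-3 & \text{for } \Sp(n,1),\ 3\leq n\leq 6,\\
6 & \text{for } \Sp(2,1),\\
11 & \text{for } \Fe.
\end{cases}
\]
Then $M$ carries a proper Morse function, bounded below, whose critical points all have index at most $m$. In particular, there is a $K(\Gamma,1)$ complex of dimension at most $m$, and
\[ H_i(\Gamma;V)=H^i(\Gamma;V)=0 \]
for every $i>m$ and every $\Gamma$--module $V$.
\end{thm}

The theorem applies, for instance, to every infinite index subgroup of a torsion-free cocompact lattice. Combining it with the examples above gives the exact size of the gap.

\begin{cor}[{\bf The sharp gap}]\label{cor:gap}
Let $n\geq 7$ and let $\Gamma<\Sp(n,1)$ be discrete and torsion-free, with no parabolic elements. Either $\Gamma$ is a cocompact lattice and $\hd(\Gamma)=\cd(\Gamma)=4n$, or $\hd(\Gamma)\leq\cd(\Gamma)\leq 4n-4$. The value $4n-4$ occurs.
\end{cor}

\begin{rem}\label{rem:intro}\quad
\begin{enumerate}
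\item Connell--McReynolds--Wang \cite{CMW23} replaced the barycenter map of \cite{CFM} by a flow, and obtained homological vanishing without finite generation. Their bounds depend on the critical exponent $\delta(\Gamma)$. They reach $\hd(\Gamma)\leq 4n-3$ when $\delta(\Gamma)<4n-2$, and $\hd(\Gamma)\leq 11$ in $\Fe$ when $\delta(\Gamma)<14$. These hypotheses already fail for lattices in $\Sp(n-1,1)$ and $\Spin(8,1)$. They also bound $\cd(\Gamma)$ by Morse theory, under a growth condition on Patterson--Sullivan measures. To our knowledge, $4n-2$ and $12$ have remained the best general bounds; see the account in \cite[\S1.1]{CMW25}.

\item Some restriction on parabolics is needed. As noted in \cite{CFM}, a lattice in a horospherical subgroup has homological dimension $dn-1$.

\item We do not determine the optimal bound in the remaining cases. It is $4n-4$ or $4n-3$ for $3\leq n\leq 6$, it lies between $4$ and $6$ for $\Sp(2,1)$, and it lies between $8$ and $11$ for $\Fe$. For $\Sp(2,1)$ the number $6$ is the one in \cite{CFM}, and only the form of the conclusion and the hypotheses are improved.
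\end{enumerate}
\end{rem}

\subsection{Stable hypersurfaces}

We write
\[ Q=dn+d-2,\qquad \sigma=dn+3d-4, \]
so that $Q$ is the volume entropy of $X$ and $\mathrm{Ric}=-\sigma$. When $X\neq\Hy^2_{\mathbb H}$, define $h_X>0$ by
\begin{equation}\label{eq:hX}
h_X^2=\frac{16(4n-1)(2n-5)}{3n-7}\quad(\F=\mathbb H,\ n\geq 3),\qquad h_X=20\quad (\F=\mathbb O).
\end{equation}

Let $\Sigma\subset M$ be a smooth hypersurface, not necessarily complete, with unit normal $\nu$, shape operator $A=\nabla\nu$ and mean curvature $H=\tr A$. Given $\psi\in C^\infty(M)$, we call $\Sigma$ \textbf{$\psi$--stable} if $H=\psi$ on $\Sigma$ and
\begin{equation}\label{eq:stable}
\int_\Sigma\big(|A|^2-\sigma+\partial_\nu\psi\big)\zeta^2\leq\int_\Sigma|\nabla\zeta|^2
\end{equation}
for all compactly supported Lipschitz functions $\zeta$ on $\Sigma$. These are the first and second order conditions for the boundary of a set $E$ to minimize $\Per(E)-\int_E\psi$. Our main technical result holds for every $M$, of finite or infinite volume.

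\begin{thm}[{\bf The stability bound}]\label{thm:stab}
Let $X\neq\Hy^2_{\mathbb H}$ and $0<h_0<h_X$. There are $\eta,C>0$, depending only on $X$ and $h_0$, with the following property. If $0\leq\psi\leq h_0$ and $|\nabla\psi|\leq\eta$, then every $\psi$--stable hypersurface $\Sigma\subset M$ satisfies
\begin{equation}\label{eq:poincare}
\int_\Sigma\zeta^2\leq C\int_\Sigma|\nabla\zeta|^2
\end{equation}
for all compactly supported Lipschitz $\zeta$. In particular, $\Sigma$ is not a closed hypersurface.
\end{thm}

The constant is close to optimal in the Cayley case. The tubes around a closed totally geodesic $8$--manifold covered by an octonionic line include a stable one with $H=2\sqrt{105}\approx 20.49$.

\paragraph{The critical exponent.}
Recall that $\delta(\Gamma)$ is the infimum of the $s$ for which $\sum_{\gamma\in\Gamma} e^{-s\dist(o,\gamma o)}$ converges. The Cheeger constant $h(M)$ is the infimum of $\Per(D)/\Vol(D)$ over compact smooth domains $D\subset M$. Parabolic elements are allowed in the next result.

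\begin{thm}[{\bf A wider exponent gap}]\label{thm:exponent}
If $X\neq\Hy^2_{\mathbb H}$ and $\Vol(M)=\infty$, then
\[ h(M)\geq h_X\qquad\text{and}\qquad \delta(\Gamma)\leq\tfrac12\Big(Q+\sqrt{Q^2-h_X^2}\Big). \]
\end{thm}

For $\Fe$ this gives $\delta(\Gamma)\leq 11+\sqrt{21}<15.59$, where Corlette's bound is $16$. For $\Sp(n,1)$ it is smaller than Corlette's bound $4n$ when $n\geq 4$, and it equals $4n-\frac23+o(1)$ as $n\to\infty$. Olbrich \cite{Olb} had shown that Corlette's inequalities are strict for convex cocompact groups.

\subsection{From hypersurfaces to homotopy type}

Put $p=m+1$ and $k=dn-p$. Thus $k=3,2,1,4$ in the four cases of Theorem~\ref{thm:main}. Leaving $\Sp(2,1)$ aside, the proof has three steps.

\medskip\noindent
{\bf Step 1 (Tubes):} Suppose that a compact set $Z\subset M$ obeys the maximum principle for $p$--dimensional minimal submanifolds. Then a tube of suitable radius around $Z$ has mean curvature less than $h_X$, in a weak sense. This is a version of the Heintze--Karcher comparison \cite{HK}.

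\smallskip\noindent
{\bf Step 2 (Bubbles):} Minimize $\Per(E)-\int_E\psi$ among sets containing the tube. Since $\Vol(M)=\infty$, the minimizer has nonempty boundary. By Step 1 this boundary misses the tube, so it is stable, which contradicts Theorem~\ref{thm:stab}. If $Z$ is allowed to have boundary in a compact set $K$, the same argument confines $Z$ to a compact set depending only on $K$.

\smallskip\noindent
{\bf Step 3 (Convexity):} By duality, confinement yields an exhaustion function on $M$ whose Hessian has positive trace on every $p$--plane. Its critical points have index less than $p$.

\medskip
Several of these ideas have earlier sources. Bubbles of prescribed mean curvature, and their use in constructing mean convex functions, come from Gromov \cite{Gro}. The weak notion of minimal variety is White's \cite{Whi}. Step 3 follows the theory of $p$--convexity of Sha \cite{Sha}, Wu \cite{Wu} and Harvey--Lawson \cite{HL}. The identity behind Theorem~\ref{thm:stab} is a hypersurface form of Corlette's Bochner formula \cite{Cor92}, and we combine it with stability in the manner of Schoen--Yau \cite{SY}. Fr\k{a}czyk--Lowe \cite{FL} studied minimal submanifolds of codimension at most two in closed Cayley hyperbolic manifolds by a different method, based on monotonicity formulas and the spectral gap.

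\paragraph{Layout.}
Theorem~\ref{thm:stab} is proved in \S\ref{sec:estimate}. Section~\ref{sec:bubbles} constructs the bubbles and estimates the tubes. Theorem~\ref{thm:main} is proved in \S\ref{sec:proof} and Theorem~\ref{thm:exponent} in \S\ref{sec:exponent}. Two elementary computations are postponed to \S\ref{sec:computations}.

\section{The main curvature estimate}\label{sec:estimate}

\subsection{An operator on symmetric tensors}

For a unit tangent vector $u$, let $\Pi_u$ be the orthogonal projection onto the $\F$--line containing $u$. It has rank $d$, and the curvature tensor satisfies
\begin{equation}\label{eq:jacobi}
R(\cdot,u)u=-(\Id+3\Pi_u-4u\otimes u).
\end{equation}
If $\F=\mathbb H$, then $\Pi_u=\sum_{a=0}^3J_au\otimes J_au$, where $J_0=\Id$ and $J_1,J_2,J_3$ give the quaternionic structure. If $\F=\mathbb O$, then
\[ \Pi_u=\tfrac12\Big(\Id+\sum_{\alpha=1}^9\ip{I_\alpha u,u}I_\alpha\Big), \]
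where $I_1,\dots,I_9$ are the anticommuting symmetric involutions that define the $\Spin(9)$--structure (see \cite{Fri}). In that case $\Id,I_1,\dots,I_9$ are pairwise orthogonal for the trace inner product, and each has squared norm $16$.

For a symmetric endomorphism $A$ of a tangent space, set
\[
\T A=\sum_{a=0}^3J_a^{-1}AJ_a\quad(\F=\mathbb H),\qquad
\T A=\tfrac12\Big((\tr A)\Id+\sum_{\alpha=1}^9\tr(AI_\alpha)I_\alpha\Big)\quad(\F=\mathbb O).
\]
In both cases, for unit vectors $u$,
\begin{equation}\label{eq:T}
\ip{(\T A)u,u}=\tr(A\Pi_u),\qquad \T(u\otimes u)=\Pi_u.
\end{equation}
The first formula shows that $\T$ is globally defined and parallel. The definitions show that $\T/d$ is an orthogonal projection whose range contains $\Id$ and every $\Pi_u$. Projecting further onto the span of $\Pi_u$ and $\Id-\Pi_u$ gives
\begin{equation}\label{eq:Tlower}
\ip{\T A,A}\geq\big(\tr A\Pi_u\big)^2+\frac{(\tr A-\tr A\Pi_u)^2}{n-1}.
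\end{equation}

\subsection{Proof of the stability bound}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Extend the shape operator by $A\nu=0$. Write $\Pi=\Pi_\nu$ and $S=\tr(A\Pi)$, and let $Y$ be the component of $(\T A)\nu$ tangent to $\Sigma$. Then $|Y|\leq d|A|$. The proof consists in computing the divergence of $Y$ and comparing the result with \eqref{eq:stable}.

\paragraph{Step 1 (A Bochner formula):}
We claim that there is a constant $c=c(X)$ such that, for every locally defined smooth function $f$,
\begin{equation}\label{eq:bochner}
\dv\big(\T\Hess f-\Hess f\big)=c\,\nabla f.
\end{equation}
Put $B=\Hess f$. In an orthonormal frame let $R_{kijl}=\ip{R(e_k,e_i)e_j,e_l}$ and $(\mathring RB)_{ij}=\sum_{k,l}R_{kijl}B_{kl}$. By \eqref{eq:jacobi} and \eqref{eq:T},
\[ 3(\T B-B)=\big(B-(\tr B)\Id\big)-\mathring RB. \]
The divergence of $B-(\tr B)\Id$ is $\mathrm{Ric}(\nabla f)=-\sigma\nabla f$. Since $R$ is parallel and antisymmetric in its first two indices,
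\[ (\dv\mathring RB)_j=\tfrac12\sum_{i,k,l}R_{kijl}(\nabla_iB_{kl}-\nabla_kB_{il})
=\tfrac12\sum_{i,k,l}R_{kijl}\ip{R(e_i,e_k)\nabla f,e_l}. \]
The right side is a parallel symmetric endomorphism applied to $\nabla f$. The holonomy group is transitive on the unit sphere, so this endomorphism is a scalar. This proves \eqref{eq:bochner}.

\paragraph{Step 2 (Restricting to a hypersurface):}
We show that on every hypersurface
\begin{equation}\label{eq:identity}
\dv_\Sigma Y=\ip{\T A,A}-|A|^2+\tr(A^2\Pi)-HS+d(d-1)(n-1).
\end{equation}
Locally, let $f$ be the signed distance to $\Sigma$. Extend $\nu$ and $A$ as $\nabla f$ and $\Hess f$, and extend $H,S,Y$ accordingly. By \eqref{eq:T} we have $(\T A-A)\nu=Y+S\nu$. Taking divergences and using \eqref{eq:bochner} gives
\[ \ip{\T A,A}-|A|^2+c=\dv_\Sigma Y+\partial_\nu S+HS. \]
Along a normal geodesic $\Pi$ is parallel and $\nabla_\nu A=-A^2-R(\cdot,\nu)\nu$. Hence
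\[ \partial_\nu S=4(d-1)-\tr(A^2\Pi). \]
This proves \eqref{eq:identity} up to the value of its constant term, which depends only on $X$.

To find that term, take $\Sigma$ to be a horosphere. Then $A=\Id+\Pi-2\nu\otimes\nu$, so $\T A=d\Id+(d-2)\Pi$ and $Y=0$. Moreover $S=2(d-1)$, $H-S=d(n-1)$ and $|A|^2-\tr(A^2\Pi)=d(n-1)$. The constant is therefore
\[ HS-dH-(d-2)S+d(n-1)=(d-2)(H-S)+d(n-1)=d(d-1)(n-1). \]

\paragraph{Step 3 (A pointwise inequality):}
Since $\Pi$ has rank $d$ and $A\nu=0$, the Cauchy--Schwarz inequality gives $\tr(A^2\Pi)\geq S^2/(d-1)$. Put $b=d(d-1)(n-1)-\sigma$. From \eqref{eq:Tlower} and \eqref{eq:identity},
\begin{equation}\label{eq:quadratic}
\dv_\Sigma Y+|A|^2-\sigma\ \geq\ \frac{d}{d-1}S^2+\frac{(H-S)^2}{n-1}-HS+b.
\end{equation}
We check in \S\ref{sec:firstcomp} that $b>0$, and that the minimum over $S$ of the right side is $b(1-H^2/h_X^2)$. If $0\leq H\leq h_0$, it follows that
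\begin{equation}\label{eq:pointwise}
\dv_\Sigma Y+|A|^2-\sigma\geq\beta:=b\,(1-h_0^2/h_X^2)>0.
\end{equation}

\paragraph{Step 4 (Using stability):}
Take $\eta=\beta/2$, and let $\|\cdot\|$ be the norm of $L^2(\Sigma)$. By \eqref{eq:stable},
\[ \|\zeta A\|^2\leq\|\nabla\zeta\|^2+(\sigma+\eta)\|\zeta\|^2. \]
Multiply \eqref{eq:pointwise} by $\zeta^2$ and integrate by parts. Using the last inequality twice,
\begin{align*}
\beta\|\zeta\|^2&\leq 2d\,\|\nabla\zeta\|\,\|\zeta A\|+\|\nabla\zeta\|^2+\eta\|\zeta\|^2\\
&\leq(2d+1)\|\nabla\zeta\|^2+2d\sqrt{\sigma+\eta}\,\|\nabla\zeta\|\,\|\zeta\|+\tfrac\beta2\|\zeta\|^2.
\end{align*}
This implies \eqref{eq:poincare}. On a closed hypersurface, $\zeta=1$ would give a contradiction.
\end{proof}

\section{Bubbles and tubes}\label{sec:bubbles}

From now on $\Vol(M)=\infty$. We use the following results of Corlette, in which $\lambda_0(M)$ is the bottom of the $L^2$--spectrum of $-\Delta$.

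\begin{thm}[{\cite[Thms 4.2 and 4.4]{Cor90}}]\label{thm:corlette}
We have $\lambda_0(M)=\delta(\Gamma)(Q-\delta(\Gamma))$ if $\delta(\Gamma)\geq Q/2$, and $\lambda_0(M)=Q^2/4$ otherwise. If $\Gamma$ is not a lattice, then $\delta(\Gamma)\leq 4n$ in $\Sp(n,1)$ and $\delta(\Gamma)\leq 16$ in $\Fe$.
\end{thm}

\subsection{Existence of bubbles}

We refer to \cite{Mag} for sets of finite perimeter. For such a set $E$, we write $\Per(E;U)$ for its perimeter in $U$ and $\partial E$ for the support of its perimeter measure.

\begin{lemma}\label{lem:iso}
If $E\subset M$ has finite volume and finite perimeter, then $\Vol(E)\leq\Per(E)$.
\end{lemma}

\begin{proof}
Let $s=Q-1$, so that $s>\delta(\Gamma)$ by Theorem~\ref{thm:corlette}. On functions of $t=\dist(\cdot,o)$, the Laplacian of $X$ is $\partial_t^2+((dn-1)\coth t+(d-1)\tanh t)\partial_t$. Hence
\[ \Delta(\cosh t)^{-s}=-s(Q-s)(\cosh t)^{-s}-s(s-d+2)(\cosh t)^{-s-2}. \]
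The series $u=\sum_{\gamma\in\Gamma}(\cosh\dist(\cdot,\gamma o))^{-s}$ thus defines a smooth positive function on $M$ with $\Delta u\leq-su$ and $|\nabla u|\leq su$. The field $W=-\nabla u/(su)$ satisfies $|W|\leq 1$ and $\dv W\geq 1$. Apply the divergence theorem on $E$ to $\zeta_jW$, where the $\zeta_j$ are cutoff functions increasing to $1$ with $|\nabla\zeta_j|\leq 1/j$.
\end{proof}

\begin{prop}\label{prop:bubble}
Let $X,h_0,\eta,C$ be as in Theorem~\ref{thm:stab}. Let $\psi\in C_c^\infty(M)$ satisfy $0\leq\psi\leq h_0$ and $|\nabla\psi|\leq\eta$, and let $O\subset M$ be a bounded open set, possibly empty. Then
\[ \mathcal F(E)=\Per(E)-\int_E\psi \]
has a minimizer $E$ among sets of finite volume containing $O$. If $\zeta$ is a bounded Lipschitz function on $M$ that vanishes near $\partial E\cap\overline O$, then
\begin{equation}\label{eq:bubblepoincare}
\int_{\partial E}\zeta^2\leq C\int_{\partial E}|\nabla\zeta|^2.
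\end{equation}
\end{prop}

\begin{proof}
Along a minimizing sequence the perimeters are bounded, because $\psi$ is integrable. The volumes are then bounded by Lemma~\ref{lem:iso}. A subsequence converges in $L^1_{\mathrm{loc}}$ to a set $E\supset O$ of finite volume. Since $\psi$ has compact support, $\mathcal F$ is lower semicontinuous, so $E$ is a minimizer.

In $M\setminus\overline O$ the set $E$ minimizes $\mathcal F$ under all compactly supported changes. By the standard regularity theory (see \cite[Part III]{Mag} and \cite{Mor}), $\partial E\setminus\overline O$ is a smooth hypersurface away from a relatively closed set of Hausdorff dimension at most $dn-8$. Moreover, the perimeter of $E$ in small balls of radius $t$ is $O(t^{dn-1})$, locally uniformly in $M\setminus\overline O$. The smooth part is $\psi$--stable, so it satisfies \eqref{eq:poincare}.

Suppose first that $\zeta$ has compact support. Given $\eps>0$, cover the singular points in its support by finitely many balls whose radii satisfy $\sum t_i^{dn-3}<\eps$. For each ball take a cutoff that vanishes on it, equals $1$ outside its double, and has gradient at most $1/t_i$. The minimum of these cutoffs has Dirichlet energy $O(\eps)$ on $\partial E$, and it equals $1$ outside a set of area $O(\eps)$. Multiply $\zeta$ by it, apply \eqref{eq:poincare}, and let $\eps\to0$. For general $\zeta$, use the cutoffs $\zeta_j$ from Lemma~\ref{lem:iso} and the finiteness of $\Per(E)$.
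\end{proof}

\subsection{Tubes around stationary sets}

Recall that $p=m+1=dn-k$. For a symmetric form $B$, let $\tr_PB$ be its trace on a $p$--plane $P$, and let $\tr_pB=\min_P\tr_PB$. Let $K$ and $Z$ be compact subsets of $M$. Following White \cite{Whi}, we say that $Z$ is \textbf{stationary outside $K$} if
\[ \tr_p\Hess f(x)\leq 0 \]
whenever $x\in Z\setminus K$, the function $f$ is smooth near $x$, and $f|_Z$ has a local maximum at $x$. The model example is a compact $p$--dimensional minimal submanifold with boundary in $K$.

Write $\rho=\dist(\cdot,Z)$ and $\rho_K=\dist(\cdot,K)$, with $\rho_K=\infty$ if $K$ is empty. Define
\begin{equation}\label{eq:Theta}
\Theta(t)=(k-1)\coth t+p\kappa\tanh\kappa t,\qquad \kappa^2=\frac{\sigma-k+1}{p}=1+\frac{3(d-1)}{p}.
\end{equation}
Note that $\kappa\leq 2$ in all cases.

\begin{lemma}\label{lem:tube}
Let $Z\neq\emptyset$ be stationary outside $K$. Then $\Delta\rho\leq\Theta(\rho)$ in the sense of distributions on the open set $\{0<\rho<\min(\rho_K,\frac12)\}$. If $k=1$, this holds on all of $\{0<\rho<\rho_K\}$.
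\end{lemma}

\begin{proof}
The function $\rho$ is locally semiconcave on $M\setminus Z$. So it has a second order expansion almost everywhere, and the singular part of $\Delta\rho$ is nonpositive. It therefore suffices to prove that $\Delta u(y)\leq\Theta(r)$ whenever $y$ lies in the given open set, $r=\rho(y)$, and $u$ is a smooth function near $y$ with $u\leq\rho$ and $u(y)=r$.

Let $\gamma\colon[0,r]\to M$ be a shortest geodesic from a point $x\in Z$ to $y$. Then $x\notin K$. Lift $\gamma$ and neighborhoods of its endpoints to $X$, and identify the tangent spaces along $\gamma$ by parallel transport. Near $(x,y)$ the function
\[ \Psi(x',y')=u(y')-\dist_X(x',y') \]
is smooth. It is nonpositive when $x'\in Z$, and it vanishes at $(x,y)$. In particular, $\nabla u(y)=\gamma'$ and $\Hess u(\gamma',\gamma')\leq0$.

For a unit vector $e\perp\gamma'$, let $a(e)=-\ip{R(e,\gamma')\gamma',e}\geq 1$. This number is constant along $\gamma$. For a function $w$ on $[0,r]$, the length of the curve $t\mapsto\exp_{\gamma(t)}(sw(t)e)$ has second derivative
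\[ I(w,e)=\int_0^r\big(w'^2+a(e)w^2\big)\,dt \]
at $s=0$. We use two choices of $w$, both equal to $1$ at $t=r$:
\[ w_0(t)=\frac{\sinh t}{\sinh r},\qquad w_1(t)=\frac{\cosh\kappa t}{\cosh\kappa r}. \]
The variation given by $w_0$ fixes $x$, so
\begin{equation}\label{eq:normal}
\Hess u(e,e)\leq I(w_0,e)\qquad\text{for all unit } e\perp\gamma'.
\end{equation}

Next put $\ell=\cosh\kappa r$ and define $f(\exp_xv)=\Psi(\exp_xv,\exp_y(\ell v))$ for small $v$. Then $f|_Z$ has a local maximum at $x$, and $\nabla f(x)=\gamma'$. The variation given by $\ell w_1$ shows that
\[ \Hess f(e,e)\geq\ell^2\big(\Hess u(e,e)-I(w_1,e)\big)\qquad\text{for all unit } e\perp\gamma'. \]
Apply stationarity to $\exp(jf)$ for $j=1,2,\dots$. We get $p$--planes $P_j\subset T_xM$ on which $\Hess f+j\,df\otimes df$ has nonpositive trace. Any limit $P$ of these planes is orthogonal to $\gamma'$ and satisfies $\tr_P\Hess f\leq0$. If $e_1,\dots,e_p$ is an orthonormal basis of $P$, then
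\begin{equation}\label{eq:tangent}
\sum_{i=1}^p\Hess u(e_i,e_i)\leq\sum_{i=1}^pI(w_1,e_i).
\end{equation}

Complete this basis to an orthonormal basis of $(\gamma')^\perp$ with $k-1$ further vectors. Let $a\geq k-1$ be the sum of $a(e)$ over these further vectors, so that $\sum_{i\leq p}a(e_i)=\sigma-a$. Adding \eqref{eq:normal} for the further vectors to \eqref{eq:tangent}, we obtain
\[ \Delta u(y)\leq\int_0^r\Big(p\,w_1'^2+(\sigma-a)w_1^2+(k-1)w_0'^2+a\,w_0^2\Big)\,dt. \]
If $k=1$, then $a=0=k-1$. If $k\geq2$, then $r<\frac12$, so $\coth t>2\geq\kappa$ on $(0,r]$. Hence $w_0/w_1$ is increasing and $w_0\leq w_1$. In either case we may replace $a$ by $k-1$, which gives
\[ \Delta u(y)\leq p\int_0^r(w_1'^2+\kappa^2w_1^2)\,dt+(k-1)\int_0^r(w_0'^2+w_0^2)\,dt=\Theta(r).\qedhere \]
\end{proof}

The values of $m$ in Theorem~\ref{thm:main} are dictated by the next lemma, which is proved in \S\ref{sec:secondcomp}.

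\begin{lemma}\label{lem:numerics}
If $X\neq\Hy^2_{\mathbb H}$, there is $r\in(0,\frac12)$ with $\Theta(r)<h_X$.
\end{lemma}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Confining stationary sets}

\begin{prop}\label{prop:volume}
There is $r=r(X)\in(0,\frac12)$ with the following property. For each compact $K\subset M$ there is a constant $C_K$ such that every compact $Z$ that is stationary outside $K$ satisfies
\[ \Vol\{\rho<r\}\leq C_K. \]
If $K$ is empty, then so is $Z$.
\end{prop}

\begin{proof}
We may assume that $Z\neq\emptyset$.

\paragraph{The case \boldmath$X\neq\Hy^2_{\mathbb H}$.}
By Lemma~\ref{lem:numerics}, we can fix $0<r<r'<\frac12$ and $0<h_1<h_0<h_X$ such that $\Theta\leq h_1$ on a neighborhood of $[r,r']$. Choose $\psi$ as in Proposition~\ref{prop:bubble} with $\psi=h_0$ on $\{\rho\leq1\}$. Let $E$ be the minimizer for the obstacle
\[ O=\{\rho<r\}\cup\{\rho_K<1\}. \]

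We claim that $E$ contains $\{\rho<r'\}$, up to a null set. Let $\chi=1-\mathbf 1_E$. Let $\xi$ be the function of $\rho$ that equals $1$ for $\rho\leq r$, equals $0$ for $\rho\geq r'$, and is linear in between. The function $v=\mathbf 1_E+\xi\chi$ takes values in $[0,1]$ and equals $1$ on $O$. By the coarea formula and minimality,
\[ \int|Dv|-\int\psi v=\int_0^1\mathcal F(\{v>t\})\,dt\geq\mathcal F(E). \]
Since $Dv=(1-\xi)D\mathbf 1_E+\chi\nabla\xi$, this gives
\begin{equation}\label{eq:compare1}
h_0\int\xi\chi\leq\int\chi|\nabla\xi|-\int\xi\,|D\chi|.
\end{equation}

On the other hand, $\xi\chi$ is supported in the compact set $\{r\leq\rho\leq r',\ \rho_K\geq1\}$. By Lemma~\ref{lem:tube}, $\Delta\rho\leq h_1$ near this set. Let $\chi_j\geq0$ be mollifications of $\chi$, so that locally $\chi_j\to\chi$ in $L^1$ and $|\nabla\chi_j|\to|D\chi|$ weakly as measures. For large $j$ we may test the inequality $\Delta\rho\leq h_1$ against $\xi\chi_j$. Using $|\nabla\rho|=1$ and $\ip{\nabla\rho,\nabla\xi}=-|\nabla\xi|$, we get
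\[ \int\chi_j|\nabla\xi|-\int\xi|\nabla\chi_j|\leq-\int\ip{\nabla\rho,\nabla(\xi\chi_j)}\leq h_1\int\xi\chi_j. \]
Let $j\to\infty$ and compare with \eqref{eq:compare1}. Since $h_1<h_0$, we conclude that $\xi\chi=0$ almost everywhere, which is the claim.

It follows that $\partial E\cap\overline O\subset\{\rho_K\leq1\}$. If $K$ is empty, then \eqref{eq:bubblepoincare} with $\zeta=1$ gives $\Per(E)=0$. By Lemma~\ref{lem:iso} we get $\Vol(E)=0$, contradicting $E\supset O\neq\emptyset$.

Otherwise, fix a compact smooth domain $D$ whose interior $D^\circ$ contains $\{\rho_K\leq3\}$. Apply \eqref{eq:bubblepoincare} to a $1$--Lipschitz function that is $0$ on $\{\rho_K\leq2\}$ and $1$ on $\{\rho_K\geq3\}$. This gives $\Per(E)\leq(1+C)\Per(E;D^\circ)$. Because $\psi\geq0$, minimality implies
\[ \Per(E)\leq\Per(E\cup D)\leq\Per(E;M\setminus D)+\Per(D), \]
and so $\Per(E;D^\circ)\leq\Per(D)$. By Lemma~\ref{lem:iso},
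\[ \Vol\{\rho<r\}\leq\Vol(E)\leq\Per(E)\leq(1+C)\Per(D). \]
The right side does not depend on $Z$.

\paragraph{The case \boldmath$X=\Hy^2_{\mathbb H}$.}
Here $k=1$, $p=7$ and $\kappa^2=16/7$. Theorem~\ref{thm:corlette} gives $\lambda_0(M)\geq16$. Replacing $Z$ by $Z\cup K$, we may assume that $\rho\leq\rho_K$. Put
\[ \phi=(\cosh\kappa\rho)^{-6},\qquad\phi_K=(\cosh\kappa\rho_K)^{-6},\qquad v=\phi-\phi_K\geq0. \]
These functions lie in $W^{1,2}(M)$, since $12\kappa>10=Q$.

By Lemma~\ref{lem:tube}, $\Delta\phi\geq-6\kappa^2\phi$ weakly on $\{0<\rho<\rho_K\}$. This extends across $Z$ to all of $\{\rho<\rho_K\}=\{v>0\}$. Indeed, $|\nabla\phi|=O(\rho)$, so cutting off a test function between $\rho=\eps$ and $\rho=2\eps$ produces an error $O(\Vol\{\eps<\rho<2\eps\})$, which tends to $0$. Test against $(v-\eps)_+$ and let $\eps\to0$. In the norm of $L^2(M)$, the result is
\[ \|\nabla v\|^2\leq\tfrac{96}{7}\big(\|v\|^2+\|\phi_K\|\,\|v\|\big)+\|\nabla\phi_K\|\,\|\nabla v\|. \]
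Since $4\|v\|\leq\|\nabla v\|$, we obtain $4\|v\|\leq24\|\phi_K\|+7\|\nabla\phi_K\|$. Thus $\|\phi\|$ is bounded in terms of $K$ alone, which bounds $\Vol\{\rho<\frac14\}$. If $K$ is empty, then $\phi_K=0$ and hence $\phi=0$, a contradiction.
\end{proof}

The following is the only place where parabolic elements must be excluded.

\begin{cor}\label{cor:confine}
Suppose that $\Gamma$ has no parabolic elements. For each compact $K\subset M$ there is a compact $K'\supset K$ containing every compact set that is stationary outside $K$.
\end{cor}

\begin{proof}
Let $Z$ be stationary outside $K$. Every component of $Z$ meets $K$. Otherwise, some nonempty open and closed subset of $Z$ would miss $K$. That subset would be stationary outside $\emptyset$, contrary to Proposition~\ref{prop:volume}.

Consider the thick-thin decomposition of $M$ for a sufficiently small Margulis constant, with the thin part open (see \cite{BGS}). Since there are no parabolics, the thin components are relatively compact tubes around closed geodesics, and a compact set meets only finitely many of them. Let $D_0=K$. Let $D_{i+1}$ be the union of the closed $1$--neighborhood of $D_i$ with the closures of the thin components that meet this neighborhood. Each $D_{i+1}$ is compact. Its frontier lies in the thick part, at distance at least $1$ from $D_i$.

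If $Z\not\subset D_j$, then a component of $Z$ crosses the frontiers of $D_1,\dots,D_j$. So $Z$ contains $j$ points of the thick part at mutual distances at least $1$. The balls of radius $r$ about these points are disjoint, and their volumes are bounded below by a positive constant. By Proposition~\ref{prop:volume}, $j$ is bounded in terms of $K$. Take $K'=D_j$ for some $j$ exceeding this bound.
\end{proof}

\subsection{A convex exhaustion}

Call $f$ \textbf{strictly $p$--convex} on a set if $\tr_p\Hess f>0$ there. Fix a smooth convex function $\theta\colon\mathbb R\to[0,\infty)$ that vanishes on $(-\infty,0]$ and has $\theta'>0$ on $(0,\infty)$. Wherever $f$ is strictly $p$--convex, we have $\tr_p\Hess(\theta\circ f)\geq0$, with strict inequality where $f>0$.

\begin{lemma}\label{lem:HB}
Let $K,K'$ be as in Corollary~\ref{cor:confine}. Let $L\supset K$ be compact, and let $B\subset L\setminus K'$ be compact. Then there is $f\in C^\infty(M)$ that is strictly $p$--convex on $L$, negative on $K$ and positive on $B$.
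\end{lemma}

\begin{proof}
Let $G$ be the bundle of tangent $p$--planes over $L$. Each $f\in C^\infty(M)$ defines a continuous function on the compact space $G\sqcup K\sqcup B$, given on the three pieces by $\tr_P\Hess f$, $-f$ and $f$. Suppose that none of these functions is strictly positive. By the Hahn--Banach theorem there are finite nonnegative measures $\mu_G,\mu_K,\mu_B$, not all zero, such that
\begin{equation}\label{eq:dual}
\int_G\tr_P\Hess f\,d\mu_G-\int_Kf\,d\mu_K+\int_Bf\,d\mu_B=0\qquad\text{for all }f\in C^\infty(M).
\end{equation}
Let $Z\subset L$ be the union of the support of $\mu_B$ and the projection of the support of $\mu_G$.

We claim that $Z$ is stationary outside $K$. If not, there are $x\in Z\setminus K$ and a function $g$ such that $g|_Z$ has a local maximum at $x$ and $\tr_p\Hess g(x)>0$. After subtracting $g(x)+\dist(\cdot,x)^4$, we may assume that the maximum is strict and equal to $0$. Choose concentric closed balls $D_1\subset D_2^\circ$ about $x$, disjoint from $K$, such that $g$ is strictly $p$--convex on $D_2$ and negative on $Z\cap D_2\setminus\{x\}$. Choose $\eps>0$ with $g<-\eps$ on $Z\cap(D_2\setminus D_1^\circ)$. Let $f$ be the product of $\theta(g+\eps)$ with a nonnegative cutoff that is $1$ on $D_1$ and is supported in $D_2^\circ$. Then $f\geq0$ everywhere, $f=0$ on $K$, and $\tr_p\Hess f\geq0$ on $Z$. Both $f$ and $\tr_p\Hess f$ are positive near $x$. So the left side of \eqref{eq:dual} is positive, and this contradiction proves the claim.

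By Corollary~\ref{cor:confine}, $Z\subset K'$, and hence $\mu_B=0$. Taking $f=1$ in \eqref{eq:dual} gives $\mu_K=0$. Now the argument for the claim applies at every point of $Z$, so $Z$ is stationary outside $\emptyset$. By Proposition~\ref{prop:volume}, $Z$ is empty. Thus $\mu_G=0$ as well, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Exhaust $M$ by compact sets $K_j$, with $K_0=K_1=\emptyset$ and $K_j'\subset K_{j+1}^\circ$. Here we take $\emptyset'=\emptyset$. For $j\geq1$ let $B_j=K_{j+1}\setminus K_j^\circ$. These sets cover $M$. Lemma~\ref{lem:HB} provides $f_j\in C^\infty(M)$ that is strictly $p$--convex on $K_{j+1}$, negative on $K_{j-1}$ and positive on $B_j$.

Put $g_j=\theta\circ f_j\geq0$. Then $g_j$ vanishes on $K_{j-1}$ and satisfies $\tr_p\Hess g_j\geq0$ on $K_{j+1}$. On $B_j$ it is positive and strictly $p$--convex. Since $\tr_p$ is superadditive, we can choose $c_j>0$ inductively so that $\sum_{i\leq j}c_ig_i$ is strictly $p$--convex and at least $j$ on $B_j$. The terms with $i>j$ preserve both properties on $B_j$. The locally finite sum
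\[ F=\sum_{j\geq1}c_jg_j \]
is therefore smooth, positive, proper and strictly $p$--convex on $M$.

These properties persist under small perturbations in the strong $C^2$ topology, so we may assume that $F$ is a Morse function. Its Hessian is not negative definite on any $p$--plane. Hence every critical point has index at most $p-1=m$. By \cite[Thm 3.5]{Mil}, $M$ has the homotopy type of a CW complex of dimension at most $m$. As $X$ is contractible, this complex is a $K(\Gamma,1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
A lattice with no parabolic elements is cocompact, and then $M$ is a closed aspherical $4n$--manifold. In all other cases Theorem~\ref{thm:main} applies. By \cite{Bor}, $\Sp(n-1,1)$ has a torsion-free cocompact lattice. As a subgroup of $\Sp(n,1)$ it is discrete, has no parabolic elements, and has homological and cohomological dimension $4n-4$.
\end{proof}

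\section{Critical exponent and the Cheeger constant}\label{sec:exponent}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
Suppose that a compact smooth domain $D$ satisfies $\Per(D)<h_0\Vol(D)$ for some $h_0<h_X$. Apply Proposition~\ref{prop:bubble} with $O=\emptyset$ and with $\psi=h_0$ on $D$. The minimizer $E$ has $\mathcal F(E)\leq\mathcal F(D)<0$, so $\Vol(E)>0$. But \eqref{eq:bubblepoincare} with $\zeta=1$ gives $\Per(E)=0$, which contradicts Lemma~\ref{lem:iso}. Hence $h(M)\geq h_X$.

Cheeger's inequality \cite{Che} now gives $\lambda_0(M)\geq h_X^2/4$. By Theorem~\ref{thm:corlette}, either $\delta(\Gamma)\leq Q/2$ or $\delta(\Gamma)(Q-\delta(\Gamma))\geq h_X^2/4$. The bound on $\delta(\Gamma)$ follows.
\end{proof}

For $\Sp(n,1)$, this bound is less than $4n$ exactly when $h_X^2>32n$. For $n\geq3$ that condition is equivalent to $2n^2-8n+5>0$, that is, to $n\geq4$. Since $h_X^2/(4Q)\to\frac83$ as $n\to\infty$, the bound is $4n-\frac23+o(1)$.

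\section{Two elementary computations}\label{sec:computations}

\subsection{The minimum in \eqref{eq:quadratic}}\label{sec:firstcomp}

We have $b=d(d-2)(n-1)-4(d-1)$. This equals $8n-20$ when $d=4$ and $20$ when $d=8$, so it is positive for $X\neq\Hy^2_{\mathbb H}$. The right side of \eqref{eq:quadratic} is
\[ \frac{dn-1}{(d-1)(n-1)}S^2-\frac{n+1}{n-1}HS+\frac{H^2}{n-1}+b. \]
Its minimum over $S\in\mathbb R$ is
\[ b-\frac{(d-1)(n-1)-4}{4(dn-1)}H^2. \]
This equals $b(1-H^2/h_X^2)$, because
\[ \frac{4(dn-1)\,b}{(d-1)(n-1)-4}=\begin{cases}\dfrac{16(4n-1)(2n-5)}{3n-7}&\text{if }d=4,\\[2mm] 400&\text{if }d=8.\end{cases} \]

\subsection{Proof of Lemma~\ref{lem:numerics}}\label{sec:secondcomp}

\paragraph{The quaternionic case.}
The inequalities $\coth t\leq1/t+t/3$ and $\tanh x\leq x$ give
\[ \Theta(t)\leq\frac{k-1}{t}+\tau t,\qquad\text{where }\tau=4n+8-\tfrac23(k-1). \]
Take $r=\sqrt{(k-1)/\tau}$. Then $r<\frac12$ and $\Theta(r)^2\leq4(k-1)\tau$.

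For $n\geq7$ we have $k=3$ and $4(k-1)\tau=32n+\frac{160}3$. Moreover,
\[ h_X^2-\Big(32n+\frac{160}{3}\Big)=\frac{16\,\big(6(n-2)(n-7)+1\big)}{3(3n-7)}>0. \]
For $3\leq n\leq6$ we have $k=2$ and $4(k-1)\tau=16n+\frac{88}3$. Moreover,
\[ h_X^2-\Big(16n+\frac{88}{3}\Big)=\frac{8\,(30n^2-123n+107)}{3(3n-7)}>0, \]
since the quadratic in the numerator equals $8$ at $n=3$ and increases from there.

\paragraph{The Cayley case.}
Here $k=4$, $p=12$ and $\kappa^2=11/4$. Take $r=\frac13$, so that $(\kappa r)^2=11/36$. Using $\tanh x\leq x-x^3/3+2x^5/15$ for $0\leq x\leq1$, we find
\[ \Theta(\tfrac13)\leq3\Big(3+\frac19\Big)+11\Big(1-\frac13\cdot\frac{11}{36}+\frac2{15}\Big(\frac{11}{36}\Big)^2\Big)<19.4<20=h_X. \]
This completes the proof of Lemma~\ref{lem:numerics}.\qed

\end{document}
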